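\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Law}{Law}

\title[MVMs and cosiness]{Measure-valued martingales and a cosy filtration which cannot be immersed in a Brownian one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tsirelson introduced cosiness as a necessary condition for a filtration to be immersible in a Brownian filtration, and asked whether it is also sufficient. We show that it is not. Our example has the predictable representation property with respect to a one-dimensional Brownian motion, and is Brownian after time zero. In terms of measure-valued martingales (MVMs), it is an MVM which is stable under noise but is not of Bass type. We also obtain a non-standard discrete-time filtration which is cosy in the hypercontractive sense.
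\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the innovation problem: which filtrations can be produced, in real time, from a Brownian motion? Accounts of the problem are given in \cite{Ts98,Em02}, and its discrete-time counterpart is Vershik's theory of standardness \cite{Ve}. It is known from \cite{DFST} that the predictable representation property is not enough. The main tool for proving negative results is \emph{cosiness}, introduced by Tsirelson \cite{Ts97} for Walsh's Brownian motion and developed in \cite{BEKSY,BE,Wa}. A filtration is cosy if two copies of it can be made arbitrarily close while the correlation between their martingales stays below a constant $\rho<1$. Every filtration immersed in a Brownian one is cosy, and Tsirelson asked in \cite{Ts98} whether the converse holds.

The closest earlier work is that of \'Emery and Schachermayer \cite{ES}, who studied two variants in discrete time. I-cosiness, where the copies are independent in the remote past, is equivalent to standardness. D-cosiness, where the copies of diffuse random variables only have to be almost surely different, is strictly weaker. In continuous time, \'Emery \cite{Em05} gave a self-coupling criterion which singles out the Brownian filtrations among those that are Brownian after zero. These results do not cover a uniform bound on the correlation, and to our knowledge the original question has remained open.

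We answer it in the negative (Theorem~\ref{thm:main}). The question can be restated in the measure-valued language of Beiglb\"ock, Cox, Huesmann and K\"allblad \cite{BCHK}. A filtration is described by the MVM $\xi_t$ of conditional laws of a generating random variable, and the two properties in question become:
\begin{itemize}
\item $\xi$ is of Bass type, that is, a pushforward of the MVM of a Brownian path;
\item two copies of $\xi$ with correlation below one can stay uniformly close in Wasserstein distance.
\end{itemize}
The key observation of \cite{BCHK} is that the Wasserstein distance between two MVMs is always a submartingale, and is a martingale when one MVM is carried to the other by an optimal transport. The difficulty in our problem involves a similar monotonicity. A cosy coupling injects noise on each of infinitely many time intervals, and distance, once created, cannot be removed on average. If every interval is to have a macroscopic effect, the errors must combine by a maximum and not by a sum.

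We therefore arrange the following dichotomy for a distance of maximum type. First, under any coupling, this distance can hardly decrease. Second, there is a transport, given by predictable reflections of the driving Brownian motion, under which it hardly exceeds the larger of its previous value and the noise level. To achieve this we treat the coupling as the prover in an interactive proof: the reflections encode a certificate that the two copies are close, and later Brownian increments test the certificate.

Several tools come from coding and complexity theory. We use low-degree extensions and tests \cite{BFLS}, with a square-root saving as in \cite{AW}; the test for vanishing on a grid from \cite{BS}; the Hankel matrices of Peterson's decoding algorithm \cite{Pe}; and Newman's sampling argument \cite{New}. Our way of drawing a challenge is related to \cite{BM}, and the function $\Psi$ of Section~\ref{sec:con} is the min-sum rule for decoding parity checks.

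\subsection{Notation}

We write $h_\#\mu$ for a pushforward and $\W_1$ for the $1$-Wasserstein distance. The field with $q$ elements is $\FF_q$. A binary vector $z$ is identified with its support, and its weight $|z|$ is the size of the support. For an integer $k$, let $E_k$ be the space of matrices over $\FF_2$ with $k^{120}$ rows and $k^3$ columns, and put
\[
\|x\|:=\frac1k\max\{|z|: z\text{ is a row of }x\},\qquad x\in E_k .
\]
No attempt is made to optimise exponents.

\section{Basics on self-joinings and measure-valued martingales}\label{sec:basic}

All filtrations satisfy the usual conditions. A filtration $\F$ is \emph{immersed} in a larger filtration $\G$ if every $\F$-martingale is a $\G$-martingale. We call $\F$ \emph{immersible} if an isomorphic copy of it is immersed in the natural filtration of a Brownian motion with finitely or countably many coordinates.

\begin{definition}[Tsirelson \cite{Ts97}]
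A \emph{self-joining} of $\F$ consists of two copies $\F',\F''$ of $\F$ immersed in a common filtration $\G$. The copies of a random variable $X$ are denoted $X',X''$. The self-joining has \emph{correlation at most $\rho$} if
\[
|d\langle M',N''\rangle|\le\rho\,\big(d\langle M'\rangle\, d\langle N''\rangle\big)^{1/2}
\]
for all square-integrable $\F$-martingales $M,N$. The filtration is \emph{cosy} if there is a sequence of self-joinings, each with correlation at most some $\rho<1$, along which $X'-X''\to0$ in probability for every $\F_\infty$-measurable $X$.
\end{definition}

Suppose that $\F_\infty$ is generated, up to null sets, by a random variable $\Xi\in[0,1]$. Then $\xi_t:=\Law(\Xi\,|\,\F_t)$ is an MVM, meaning that $\xi_t(f)$ is a martingale for every bounded Borel $f$. We take its c\`adl\`ag version; it terminates at $\delta_\Xi$. Extending the Bass MVM of \cite{BCHK} to path space, we say that an MVM is \emph{of Bass type} if it has the law of $(h_\#\eta_t)_{t\ge0}$, where $\eta_t=\Law(W\,|\,\F^W_t)$ for a Brownian motion $W$ of at most countable dimension and $h$ is Borel.

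\begin{lemma}\label{lem:mvm}
\begin{itemize}
\item[i)] Along a sequence of self-joinings, $\sup_t\W_1(\xi'_t,\xi''_t)\to0$ in probability if and only if $X'-X''\to0$ in probability for every $X$.
\item[ii)] $\F$ is immersible if and only if $\xi$ is of Bass type.
\item[iii)] If $\xi$ is of Bass type, the convergence in i) holds along a sequence of self-joinings in each of which $\F'_s$ and $\F''_s$ are independent for some $s>0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Both $\xi'$ and $\xi''$ are MVMs in $\G$, so $\W_1(\xi'_t,\xi''_t)$ is a bounded submartingale \cite[Proposition~4.1\,i)]{BCHK}. Its limit is $|\Xi'-\Xi''|$. By Doob's inequality the first condition is equivalent to $\Xi'-\Xi''\to0$ in probability. This is equivalent to the second, because every $X$ is a limit in probability of continuous functions of $\Xi$.

ii) If $\F$ is immersed in $\F^W$, write $\Xi=h(W)$; then $\xi_t=h_\#\eta_t$. Conversely, if $\xi$ has the law of $h_\#\eta$, the isomorphism $f(\Xi)\mapsto f(h(W))$ carries $\xi_t$ to $h_\#\eta_t$. It therefore carries each bounded $\F$-martingale $\xi_t(f)$ to the $\F^W$-martingale $\eta_t(f\circ h)$.

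iii) Let $\tilde W$ be an independent copy of $W$ and put $W^s_t:=\tilde W_{t\wedge s}+W_t-W_{t\wedge s}$. The copies of $\F$ built from $W$ and $W^s$ are immersed in the filtration of $(W,\tilde W)$ and are independent up to time $s$. As $s\to0$ we have $W^s\to W$, and $W^s$ has the law of $W$. Approximating $h$ by continuous functions gives $h(W^s)\to h(W)$ in probability.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
There are a filtration $\F$, with $\F_0$ trivial, and a one-dimensional $\F$-Brownian motion $B$ with the following properties.
\begin{itemize}
\item[i)] Every square-integrable $\F$-martingale is a constant plus a stochastic integral with respect to $B$. For each $s>0$, the filtration $(\F_t)_{t\ge s}$ is generated by $\F_s$ and $(B_t-B_s)_{t\ge s}$.
\item[ii)] $\F$ is not immersible.
\item[iii)] For each $\rho\in(0,1)$ there is a self-joining with $|d\langle B',B''\rangle_t|=\rho\,dt$, such that $X'-X''\to0$ in probability as $\rho\to1$, for every $\F_\infty$-measurable $X$.
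\end{itemize}
In particular, $\F$ is cosy, and its MVM is not of Bass type.
\end{theorem}

The three parts are proved in Sections~\ref{sec:con}, \ref{sec:first} and~\ref{sec:second} respectively.

\section{A linear test for the largest row weight}\label{sec:alg}

In this section $\bar k$ is a sufficiently large integer, and
\[
k:=\lceil\bar k^{3/2}\rceil,\qquad K:=k^3,\qquad \bar K:=\bar k^3,\qquad\delta:=k^{-3/10}.
\]
Thus $\frac12k^{2/3}\le\bar k\le k^{2/3}$. We show that, with the help of a certificate $\pi$ of which little is read, the maximum $\|x\|$ can be turned into the weight of one short vector. No certificate can make this weight much smaller than it should be.

\begin{proposition}\label{prop:alg}
There are an integer $N\le k^{269}$, a power of two $J\in[k,k^{269}]$, and $\FF_2$-linear maps
\[
O_j:E_k\times\FF_2^N\to\FF_2^{\bar K},\qquad 0\le j<J,
\]
each depending on at most $k^{71}$ coordinates of its second argument, such that:
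\begin{itemize}
\item[i)] for every $(x,\pi)$, all but a proportion $k^{-1/20}$ of the $j$ satisfy
\begin{equation}\label{eq:lower}
|O_j(x,\pi)|/\bar k\ \ge\ \min\{\|x\|,1\}-\delta;
\end{equation}
\item[ii)] there is a map $x\mapsto\pi(x)$ with $\pi(0)=0$ such that, for every $x$, all but a proportion $k^{-1/20}$ of the $j$ satisfy
\begin{equation}\label{eq:upper}
|O_j(x,\pi(x))|/\bar k\ \le\ \|x\|+\delta\|x\|^{1/2}.
\end{equation}
\end{itemize}
\end{proposition}

Let $q$ be the power of two in $[k^{67},2k^{67})$, and identify $\FF:=\FF_q$ with a vector space over $\FF_2$. Fix $I\subset\FF$ of size $m:=k^{60}$, and put $V(X):=\prod_{a\in I}(X-a)$ and $\Delta:=2Km$. Index the rows of $x\in E_k$ by $I^2$ and its columns by distinct non-zero elements of $\FF$. Each row $x_{ab}$ is then a subset of $\FF^*:=\FF\setminus\{0\}$.

For $z\subset\FF^*$ and $1\le d\le2K$, the power sum $s_d(z):=\sum_{t\in z}t^d$ is $\FF_2$-linear in $z$. The matrix $(s_{i+j}(z))_{1\le i,j\le K}$ equals $CC^{\mathsf T}$, where $C=(t^i)_{1\le i\le K,\,t\in z}$. If $|z|\le K$, the Vandermonde matrix $C$ is injective and $C^{\mathsf T}$ is surjective. Hence
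\begin{equation}\label{eq:rank}
\rank\big(s_{i+j}(z)\big)_{1\le i,j\le K}\le|z|,\quad\text{with equality if }|z|\le K.
\end{equation}
Let $Q^x_d(X,Y)$ be the polynomial of degree less than $m$ in each variable with $Q^x_d(a,b)=s_d(x_{ab})$ on $I^2$. It is $\FF_2$-linear in $x$.

A \emph{certificate} $\pi$ consists of arbitrary functions $G^1_d,G^2_d:\FF^2\to\FF$, for $1\le d\le2K$, and arbitrary sets $z(a,b)\subset\FF^*$, for $(a,b)\in\FF^2$. It has $N\le2q^3$ bits. We say that $(a,b)\in\FF^2$ \emph{passes} if every $G^i_d$ is given by a polynomial of degree at most $\Delta$ on each of the lines $\{a\}\times\FF$ and $\FF\times\{b\}$, and
\[
s_d(z(a,b))=Q^x_d(a,b)+V(a)G^1_d(a,b)+V(b)G^2_d(a,b),\qquad1\le d\le2K.
\]
These conditions can be written as $T_{ab}(x,\pi)=0$ for an $\FF_2$-linear map $T_{ab}$. Together, $T_{ab}$ and $z(a,b)$ involve at most $8Kq\log_2q+q\le k^{71}$ bits of $\pi$.

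\begin{lemma}\label{lem:test}
Let $x\in E_k$ have largest row weight $w$.
\begin{itemize}
\item[i)] For any certificate, the proportion of points $(a,b)$ which pass and have $|z(a,b)|<w$ is at most $6/k$.
\item[ii)] There is a certificate $\pi(x)$, equal to zero if $x=0$, for which every point passes and has $|z(a,b)|\le w$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Call $a$ good if every $G^i_d$ has degree at most $\Delta$ on $\{a\}\times\FF$. If at most $\Delta$ values are good, at most a proportion $\Delta/q\le6/k$ of the points pass. Otherwise, interpolating between $\Delta+1$ good lines gives polynomials $\tilde G^i_d$, of degree at most $\Delta$ in each variable, which agree with $G^i_d$ on these lines. If $(a,b)$ passes, then $G^i_d(\cdot,b)$ and $\tilde G^i_d(\cdot,b)$ have degree at most $\Delta$ and agree at $\Delta+1$ points, so they coincide. Consequently
\[
S_d:=Q^x_d+V(X)\tilde G^1_d+V(Y)\tilde G^2_d
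\]
equals $s_d(z(a,b))$ at every point which passes. On $I^2$ it equals $s_d(x_{ab})$.

By \eqref{eq:rank}, the matrix $(S_{i+j})_{1\le i,j\le K}$ has rank $w$ at some point of $I^2$. One of its $w\times w$ minors is therefore a non-zero polynomial, of total degree at most $3K\Delta=6k^{66}$. By the Schwartz--Zippel lemma it vanishes on at most a proportion $6k^{66}/q\le6/k$ of $\FF^2$. At any other point which passes, \eqref{eq:rank} gives $|z(a,b)|\ge w$.

ii) List the elements of each row, padding the list with zeros to length $w$. For $1\le l\le w$, let $P_l$ be the polynomial of degree less than $m$ in each variable whose value at $(a,b)\in I^2$ is the $l$-th entry in the list of $x_{ab}$. The polynomial $\sum_lP_l^d-Q^x_d$ has degree at most $\Delta$ in each variable and vanishes on $I^2$. Divide it by $V(X)$, and divide the remainder by $V(Y)$. The second remainder has degree less than $m$ in each variable and vanishes on $I^2$, so it is zero. Take the two quotients as $G^1_d$ and $G^2_d$.

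Let $z(a,b)$ be the set of non-zero elements which occur an odd number of times among $P_1(a,b),\dots,P_w(a,b)$. In characteristic two, $s_d(z(a,b))=\sum_lP_l(a,b)^d$, so every point passes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
We first define a random linear map from three independent ingredients. Let $(a,b)$ be uniform on $\FF^2$. Let $H:\FF_2^{\FF^*}\to\FF_2^{\bar K}$ have independent columns, each of which is a uniformly chosen unit vector with probability $\bar k/k$, and zero otherwise. Let $R$ be a uniformly chosen linear map from the target space of $T_{ab}$ to $\FF_2^{\bar K}$. Put
\[
O(x,\pi):=Hz(a,b)+R\,T_{ab}(x,\pi).
\]

For $\pi=\pi(x)$ the second term vanishes, and $|O|$ is dominated by a binomial variable with mean and variance at most $\bar k\|x\|$. By Chebyshev's inequality, \eqref{eq:upper} fails for $O$ with probability at most $1/(\bar k\delta^2)\le2k^{-1/15}$.

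Now let $\pi$ be arbitrary, put $w:=k\|x\|$, and condition on $(a,b)$. If this point does not pass, then $O$ is uniform on $\FF_2^{\bar K}$, and $|O|<\bar k$ has probability at most $1/\bar k$. Suppose that it passes and that $z:=z(a,b)$ has weight at least $w$. Fix $z_0\subset z$ of size $\min\{w,k\}$ and condition on $c:=H(z\setminus z_0)$. Let $\nu$ be the number of non-zero columns of $H$ indexed by $z_0$. Outside an event of probability $2k^{-1/15}$,
\[
\big|\nu-\bar k\min\{\|x\|,1\}\big|\le\delta\bar k,
\]
and in particular $\nu\le2\bar k$. If $|c|\ge3\bar k$, then $|O|\ge\bar k$. If $|c|<3\bar k$, then with probability at least $1-2\bar k\cdot5\bar k/\bar K$ the $\nu$ unit vectors are distinct and avoid the support of $c$, so that $|O|\ge\nu$. Together with Lemma~\ref{lem:test}\,i), this shows that \eqref{eq:lower} fails for $O$ with probability at most $6/k+2k^{-1/15}+11/\bar k\le3k^{-1/15}$.

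Finally, take $J:=q^4$ independent samples of $O$. There are at most $2^{3q^3}$ inequalities to consider, one for each pair $(x,\pi)$ and one for each $x$. By Hoeffding's inequality, a given one fails for more than a proportion $4k^{-1/15}\le k^{-1/20}$ of the samples with probability at most $\exp(-2Jk^{-2/15})$. The sum of these probabilities is less than one, so a suitable family $(O_j)$ exists.
\end{proof}

\section{Construction of the filtration}\label{sec:con}

Fix a large integer $k_0$, and put
\[
k_n:=\lceil k_{n-1}^{3/2}\rceil,\qquad L_n:=\lceil k_n^{1/100}\rceil,\qquad\delta_n:=k_n^{-3/10},\qquad t_n:=2^{-n}.
\]
We take $k_0$ so large that all estimates stated for large $k$ hold for every $k_n$, and that
\begin{equation}\label{eq:sums}
\delta_{n+1}\le\delta_n/2,\qquad\sum_n\delta_n<1,\qquad\sum_nk_n^{-1/30}\le\frac12 .
\end{equation}
For $n\ge1$, \emph{stage $n$} occupies the interval $(t_n,t_{n-1}]$ and turns a state $Z_n$ into a state $Z_{n-1}$. When discussing stage $n$ we write $k=k_n$, $\bar k=k_{n-1}$ and $L=L_n$, and use the objects of Proposition~\ref{prop:alg}.

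\subsection{Soft bits and soft challenges}

Two copies with correlation below one cannot share many random bits exactly. We therefore attach to each discrete random choice a size, which is small whenever a small perturbation could change the choice. Put $\tau:=10^{-4}\sqrt{\log k}$ and
\[
[g]:=\sgn(g)\min\big\{1,\lceil k|g|/\tau\rceil/k\big\},\qquad g\in\mathbb R.
\]
This function is odd, takes finitely many values, has modulus one for $|g|\ge\tau$, and satisfies
\begin{equation}\label{eq:round}
\big|[g]-[\tilde g]\big|\le|g-\tilde g|/\tau+2/k.
\end{equation}

\begin{definition}
Let $g_0,g_1,\dots$ be independent standard Gaussians. A \emph{soft bit} of stage $n$ is the vector $([g_1],\dots,[g_L])$, extended periodically to a sequence $(u(e))_{e\ge1}$. It is \emph{saturated} if some entry has modulus one. A \emph{soft challenge} is the pair $(j,a)$, where $j$ is the index of the largest of $g_0,\dots,g_{J-1}$, and $a=[\gamma]$ with $\gamma$ the gap between the largest and the second largest.
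\end{definition}

By exchangeability, $j$ is uniform and independent of $a$. We also regard the constant sequence $\one=(1,1,\dots)$ as a saturated soft bit. A soft bit carries no message by itself; the message will be the relative sign of its two copies in a self-joining. To check parities of such signs we use
\[
\Psi(a;u_1,u_2,u_3):=\sgn(u_1u_2u_3)\min\{a,|u_1|,|u_2|,|u_3|\},\qquad a\ge0,
\]
which is odd in each $u_i$ and $1$-Lipschitz in each of its four variables.

\subsection{One stage}

Write elements of $E_k$ as $x=(y,A)$, where $y$ consists of the first $L_{n+1}$ rows. The state is a pair $Z_n=(U_n,A_n)$. Here $U_n$ is an array of soft bits of stage $n+1$ with the shape of $y$, and $A_n$ is a binary matrix with the shape of $A$. There are finitely many states.

Put $D:=k^{72}$. Since $y$ has at most $k^4$ entries, we can write
\begin{equation}\label{eq:expand}
O_j\big((y,A),\pi\big)_i=\lambda_{j,i}(A)+\sum_{l=1}^Dv_{j,i,l},\qquad1\le i\le\bar K,
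\end{equation}
where $\lambda_{j,i}$ is linear and each symbol $v_{j,i,l}$ stands for an entry of $y$, an entry of $\pi$, or zero. Set $\lambda_{j,i,D}:=\lambda_{j,i}$ and $\lambda_{j,i,l}:=0$ for $l<D$. Then \eqref{eq:expand} is the last term $p_D$ of the recursion
\begin{equation}\label{eq:chain}
p_0=0,\qquad p_{l-1}+v_{j,i,l}+p_l=\lambda_{j,i,l}(A),\quad1\le l\le D.
\end{equation}

The stage has three rounds.
\begin{itemize}
\item \emph{Round 1.} Draw a soft bit for each of the $N$ entries of $\pi$. Each symbol $v_{j,i,l}$ now has a soft bit $\hat v_{j,i,l}$ attached to it: the corresponding entry of $U_n$, one of the new soft bits, or $\one$, respectively.
\item \emph{Round 2.} Draw soft challenges $(j_\alpha,a_\alpha)$, for $1\le\alpha\le L$.
\item \emph{Round 3.} Draw soft bits $\hat p_{\alpha,i,l}$, for $1\le\alpha\le L$, $1\le i\le\bar K$ and $1\le l\le D$. Put $\hat p_{\alpha,i,0}:=\one$.
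\end{itemize}
This uses at most $k^{270}$ Gaussians. We take them to be the normalised increments of a Brownian motion $B$ over consecutive equal subintervals of $(t_n,t_{n-1}]$, in the order of the rounds.

The following numbers in $[-1,1]$ are called the \emph{registers} of the stage:
\begin{gather}
(-1)^ba_\alpha,\quad\text{one for each $\alpha$ and each of the $\log_2J$ binary digits $b$ of $j_\alpha$};\label{eq:reg1}\\
(-1)^{\lambda_{j_\alpha,i,l}(A_n)}\,\Psi\big(a_\alpha;\ \hat p_{\alpha,i,l-1}(e_1),\ \hat v_{j_\alpha,i,l}(e_2),\ \hat p_{\alpha,i,l}(e_3)\big),\label{eq:reg2}
\end{gather}
the latter for all $(\alpha,i,l)$ and all $e_1,e_2,e_3\in\{1,\dots,k\}$. Since $L_{n+1}\le k$, these indices cover a full period of every soft bit involved. There are at most $L(\log_2J+\bar KDk^3)\le k^{78}$ registers.

We define $U_{n-1}:=(\hat p_{\alpha,i,D})_{\alpha,i}$. The matrix $A_{n-1}$ has $\bar k^{120}-L\ge k^{78}$ rows, and we reserve a fixed row for each register. If the register has value $r$, its row consists of $\lfloor\bar k(1+r)\rfloor$ ones followed by zeros. The other rows are zero. Two values $r',r''$ of a register give rows which differ in
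\begin{equation}\label{eq:unary}
\begin{cases}
\text{at most }\bar k|r'-r''|+1\text{ places},&\text{always},\\
\text{at least }\bar k\text{ places},&\text{if }|r'|=1\text{ and }r'r''\le0.
\end{cases}
\end{equation}
We have now defined a recursion
\begin{equation}\label{eq:rec}
Z_{n-1}=\Phi_n\big(Z_n,(B_t-B_{t_n})_{t_n\le t\le t_{n-1}}\big),\qquad n\ge1.
\end{equation}

\subsection{The filtration}

An \emph{entrance law} is a sequence of laws $(\mu_n)_{n\ge0}$ such that \eqref{eq:rec}, with $Z_n\sim\mu_n$ independent of the increments, gives $Z_{n-1}\sim\mu_{n-1}$. The state spaces are finite. Starting the recursion at stage $m$ and letting $m\to\infty$ along a diagonal subsequence therefore yields an entrance law. The entrance laws form a compact convex set, and we fix an extreme point $(\mu_n)$.

By Kolmogorov's extension theorem there is a pair $(Z,B)$, unique in law, which satisfies \eqref{eq:rec} with $Z_n\sim\mu_n$, and for which $B$ is a Brownian motion in the filtration
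\[
\sigma(B_s:s\le t)\vee\sigma(Z_n:t_n\le t),\qquad t\ge0.
\]
We let $\F$ be the usual augmentation of this filtration.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,i)]
Suppose $\Gamma\in\F_0$ has probability in $(0,1)$. The increments of $B$ after $t_n$ are independent of $(\Gamma,Z_n)$. Conditioning on $\Gamma$ and on its complement thus gives two entrance laws, of which $(\mu_n)$ is a convex combination. By extremality they coincide. So $\Gamma$ is independent of $\sigma(Z_n,(B_t-B_{t_n})_{t\ge t_n})$ for every $n$. These $\sigma$-fields increase to $\F_\infty$ up to null sets, which is a contradiction. Hence $\F_0$ is trivial.

By \eqref{eq:rec}, after any time $s>0$ the filtration is generated by $\F_s$ and the increments of $B$. By It\^o's representation theorem, for $X\in L^2(\F_\infty)$ the difference $X-\E[X|\F_s]$ is a stochastic integral with respect to $B$. Such integrals form a closed subspace of $L^2$, and $\E[X|\F_s]\to\E X$ as $s\to0$.
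\end{proof}

\section{Arbitrary self-joinings and the first property: non-immersibility}\label{sec:first}

Consider any self-joining of $\F$. We \emph{decode} the two copies $u',u''$ of a soft bit as follows. If $u'$ is saturated, let $e$ be the first index with $|u'(e)|=1$; the decoded bit is $1$ if $u'(e)u''(e)<0$, and $0$ otherwise. If $u'$ is not saturated, the decoded bit is $0$. Let $y_n$ be the array decoded from $U'_n,U''_n$, and put
\[
x_n:=(y_n,\ A'_n+A''_n)\in E_{k_n}.
\]
The number $\|x_n\|$ is our distance between the copies at time $t_n$. It vanishes if $Z'_n=Z''_n$. The next result is the counterpart of the submartingale property.

\begin{proposition}\label{prop:sound}
For any self-joining and any $n\ge1$, with probability at least $1-k_n^{-1/30}$,
\[
\|x_{n-1}\|\ge\min\{\|x_n\|,1\}-\delta_n.
\]
If $\F'_{t_{n-1}}$ and $\F''_{t_{n-1}}$ are independent, then $\P(\|x_{n-1}\|\ge1)\ge1-k_n^{-1/30}$.
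\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gauss}, outside an event of probability $2/k$, all soft bits of the first copy in stages $n+1$ and $n$ are saturated, and $a'_\alpha=1$ for some $\alpha$. Let $\alpha$ be the first such index, or $\alpha=1$ if there is none, and put $j:=j'_\alpha$.

Let $\pi\in\FF_2^N$ be decoded from the two copies of Round~1. The pair $(x_n,\pi)$ is known in $\G$ at the end of Round~1. As $B'$ is a $\G$-Brownian motion, the first copy's Round~2 is independent of this pair. So $j$ is uniform and independent of $(x_n,\pi)$, and \eqref{eq:lower} holds for $O_j(x_n,\pi)$ outside an event of probability $k^{-1/20}$. Discard both exceptional events, and let $p_{\alpha,i,l}$ be the bits decoded from Round~3. There are three cases.

If $j''_\alpha\ne j$, some register \eqref{eq:reg1} has $|r'|=1$ and $r'r''\le0$. Then $\|x_{n-1}\|\ge1$ by \eqref{eq:unary}.

Suppose that $j''_\alpha=j$, and that for some $i$ and $l$ the decoded bits violate \eqref{eq:chain} with $A=A'_n+A''_n$. Take the corresponding register \eqref{eq:reg2}, with $e_1,e_2,e_3$ the indices used to decode its three soft bits. Then $|r'|=1$, and the violation says that $r'r''\le0$. Again $\|x_{n-1}\|\ge1$.

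In the remaining case \eqref{eq:chain} holds for all $i$ and $l$. Row $\alpha$ of $y_{n-1}$ is then $O_j(x_n,\pi)$, and \eqref{eq:lower} gives the first claim.

Under the independence assumption, $j''_\alpha$ is uniform and independent of $j$, so $j''_\alpha\neq j$ outside an event of probability $1/J\le1/k$. Since $3/k+k^{-1/20}\le k^{-1/30}$, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,ii)]
Suppose that $\F'_s$ and $\F''_s$ are independent for some $s>0$, and choose $n$ with $t_{n-1}\le s$. Apply the second claim of Proposition~\ref{prop:sound} at stage $n$, and the first at stages $n-1,\dots,1$. By \eqref{eq:sums}, with probability at least $\frac12$ we have $\|x_0\|\ge1-\sum_i\delta_i>0$. Hence
\begin{equation}\label{eq:far}
\P(Z'_0\ne Z''_0)\ge\tfrac12.
\end{equation}
Since $Z_0$ takes finitely many values, Lemma~\ref{lem:mvm} shows that $\F$ is not immersible.
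\end{proof}

\section{Noisy self-joinings and the second property: cosiness}\label{sec:second}

\subsection{The coupling}

Fix $\rho\in(0,1)$ and put $\theta:=10^6\sqrt{1-\rho}$. Let $(B',W)$ be a planar Brownian motion, and set
\[
\tilde B:=\rho B'+\sqrt{1-\rho^2}\,W,\qquad dB''_t:=\eps_t\,d\tilde B_t,
\]
for a predictable sign $\eps$ which we now specify. To \emph{send} a bit $b$ through a soft bit means to take $\eps=(-1)^b$ on the time intervals from which that soft bit is drawn.

We keep an extended state $(Z'_n,Z''_n,y_n)$, where $y_n$ now denotes the array of bits sent through $U_n$. As before, $x_n:=(y_n,A'_n+A''_n)$. In stage $n$ both copies follow \eqref{eq:rec}, and the signs are chosen as follows.
\begin{itemize}
\item In Round~1, send the certificate $\pi(x_n)$.
\item In Round~2, take $\eps=1$.
\item In Round~3, send through $\hat p_{\alpha,i,l}$ the term $p_l$ of \eqref{eq:chain}, computed for $x=x_n$, $\pi=\pi(x_n)$ and $j=j'_\alpha$.
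\end{itemize}
After time $t_0=1$ we take $\eps=1$. By construction,
\begin{equation}\label{eq:rows}
\text{row $\alpha$ of $y_{n-1}$ equals }O_{j'_\alpha}(x_n,\pi(x_n)).
\end{equation}

This is again a recursion on finite state spaces, driven by $(B',W)$. Start it at stage $m$ from $Z'_m=Z''_m\sim\mu_m$ and $y_m=0$. Since $B''$ is a Brownian motion, $Z'_n$ and $Z''_n$ have law $\mu_n$ for all $n\le m$. Letting $m\to\infty$ along a diagonal subsequence gives an entrance law for the extended recursion. As in Section~\ref{sec:con}, we obtain a process on the whole time axis, with a filtration $\G$ in which $(B',W)$ is a Brownian motion.

Both $(Z',B')$ and $(Z'',B'')$ have the law of $(Z,B)$. By Theorem~\ref{thm:main}\,i), their filtrations are immersed in $\G$. We thus have a self-joining with $d\langle B',B''\rangle_t=\rho\,\eps_t\,dt$, and by the representation property its correlation is at most $\rho$.

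\subsection{The errors do not accumulate}

\begin{proposition}\label{prop:complete}
For this self-joining and every $n\ge0$, with probability at least $1-\sum_{i>n}k_i^{-1/30}$,
\begin{equation}\label{eq:level}
\|x_n\|^{1/2}\le(5\theta+2/k_n)^{1/2}+2k_n^{-9/20}.
\end{equation}
\end{proposition}

\begin{proof}
The claim concerns the law of one extended state, so it suffices to prove it for the recursion started at stage $m>n$. Consider one stage, with parameters $k$ and $\bar k$, input $x$ and output $\bar x$.

Let $g',\tilde g$ be corresponding normalised increments of $B'$ and $\tilde B$. Their difference is a centred Gaussian of variance $2(1-\rho)$, so $\P(|g'-\tilde g|>\theta\tau)\le2k^{-2500}$. Call the stage \emph{regular} if $|g'-\tilde g|\le\theta\tau$ for all its Gaussians, and \eqref{eq:upper} holds for $x$ and every $j'_\alpha$. Each $j'_\alpha$ is uniform and independent of $x$. So the stage fails to be regular with probability at most $1/k+Lk^{-1/20}\le k^{-1/30}$.

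Assume that the stages $m,\dots,n+1$ are all regular, and consider one of them. If $b$ was sent through a soft bit $u$ which is used in this stage, then \eqref{eq:round} gives
\[
|u''(e)-(-1)^bu'(e)|\le\theta+2/k\quad\text{for all }e.
\]
This includes the soft bits inherited from the previous stage, and holds trivially for $\one$ and for the initial array $U_m$. The gap is $2$-Lipschitz in the maximum norm, so also $|a'_\alpha-a''_\alpha|\le2\theta+2/k$.

If $j'_\alpha\ne j''_\alpha$, both gaps are at most $2\theta\tau$. All registers with index $\alpha$ then have modulus at most $2\theta+1/k$ in both copies. If $j'_\alpha=j''_\alpha$, the registers \eqref{eq:reg1} have the same signs in both copies. In \eqref{eq:reg2}, the three bits sent add up to $\lambda_{j_\alpha,i,l}(A'+A'')$, by \eqref{eq:chain}. As $\Psi$ is odd in each $u_i$, they cancel the difference between the two prefactors. In either case every register satisfies
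\begin{equation}\label{eq:regclose}
|r'-r''|\le(2\theta+2/k)+3(\theta+2/k)=5\theta+8/k.
\end{equation}
This bound does not involve $\|x\|$. Combining it with \eqref{eq:unary}, \eqref{eq:rows} and \eqref{eq:upper},
\[
\|\bar x\|\le\max\big\{\|x\|+\delta\|x\|^{1/2},\ 5\theta+2/\bar k\big\}.
\]
In particular $\|\bar x\|^{1/2}\le\max\{\|x\|^{1/2}+\delta,\ (5\theta+2/\bar k)^{1/2}\}$. Iterating from $x_m=0$ gives
\[
\|x_n\|^{1/2}\le(5\theta+2/k_n)^{1/2}+\sum_{i>n}\delta_i,
\]
and the last sum is at most $2\delta_{n+1}\le2k_n^{-9/20}$.
\end{proof}

\subsection{Cosiness}

It remains to see that a small distance becomes exactly zero when the precision drops from $k_n$ to $k_{n-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,iii)]
Fix $n\ge1$, and let $\rho$ be so close to one that $\theta\le1/k_n$. Outside an event of probability $\sum_{i\ge n}k_i^{-1/30}$, the bound \eqref{eq:level} holds, and \eqref{eq:upper} holds for $x_n$ and every $j'_\alpha$ of stage $n$. Then $\|x_n\|^{1/2}\le3k_n^{-9/20}$. By \eqref{eq:rows}, each row of $y_{n-1}$ has weight at most
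\[
k_n^{2/3}\big(9k_n^{-9/10}+3k_n^{-3/4}\big)<1,
\]
so $y_{n-1}=0$.

Let $\Omega_n$ be the event that all soft bits and soft challenges of the stages $n+1,\dots,1$ take the same values when computed from $\tilde B$ as when computed from $B'$. These are finitely many functions of a Gaussian vector, each locally constant outside a closed null set. Hence $\P(\Omega_n)\to1$ as $\rho\to1$.

On $\Omega_n$ we have $u''=(-1)^bu'$ exactly for each of these soft bits, and the challenges agree. The cancellation leading to \eqref{eq:regclose} then gives $r'=r''$ for all registers of the stages $n,\dots,1$. If moreover $y_{n-1}=0$, it follows that $Z'_{n-1}=Z''_{n-1}$ and $x_{n-1}=0$. Since $\pi(0)=0$, only zeros are sent in the next stage, and inductively in all later ones. Therefore
\begin{equation}\label{eq:final}
\liminf_{\rho\to1}\P\big(Z'_i=Z''_i\text{ for all }i<n,\ \ \eps_t=1\text{ for all }t>t_{n-1}\big)\ge1-\sum_{i\ge n}k_i^{-1/30}.
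\end{equation}

Let $X$ be a continuous function of $Z_i$ and of finitely many increments of $B$ after $t_i$. The increments of $\tilde B-B'$ tend to zero in probability as $\rho\to1$. Applying \eqref{eq:final} with $n>i$ and letting $n\to\infty$, we find that $X'-X''\to0$ in probability. Such $X$ are dense, for convergence in probability, among all $\F_\infty$-measurable variables. Both copies have the original law, so the convergence extends to every $X$.
\end{proof}

The example also covers the hypercontractive form of cosiness from \cite{BEKSY}, which makes sense in discrete time. Recall that a filtration indexed by the negative integers is \emph{standard} if it has a copy immersed in the filtration of an independent sequence; see \cite{ES}.

\begin{corollary}
The self-joinings above satisfy
\begin{equation}\label{eq:hyper}
\E[X'Y'']\le\|X\|_{1+\rho}\,\|Y\|_{1+\rho}
\end{equation}
for all non-negative $\F_\infty$-measurable $X,Y$. Sampling $\F$ at the ends of the rounds gives a discrete-time filtration with trivial tail which is not standard, although it has self-joinings satisfying \eqref{eq:hyper} along which $X'-X''\to0$ in probability for every $X$.
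\end{corollary}

\begin{proof}
For \eqref{eq:hyper} we follow Neveu \cite{Nev}. By approximation, assume that $X$ and $Y$ are bounded and bounded away from zero. Put $p:=1+\rho$, $M_t:=\E[X^p|\F_t]$ and $N_t:=\E[Y^p|\F_t]$, and write $dM=M\phi\,dB$ and $dN=N\psi\,dB$. By It\^o's formula, the bounded process $(M'N'')^{1/p}$ has drift
\[
\frac{\rho}{2p^2}(M'N'')^{1/p}\big(2\eps\phi'\psi''-(\phi')^2-(\psi'')^2\big)\le0.
\]
It is thus a supermartingale, which gives \eqref{eq:hyper}.

Self-joinings restrict to the sampled filtration, whose tail is $\F_0$. The proof of Proposition~\ref{prop:sound} used immersion only at the ends of rounds. So \eqref{eq:far} also holds for every discrete-time self-joining whose copies are independent up to some time. If the sampled filtration were standard, resampling the independent sequence up to a remote time would give such self-joinings with $\P(Z'_0\ne Z''_0)\to0$, a contradiction.
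\end{proof}

\appendix

\section{An auxiliary estimate}

\begin{lemma}\label{lem:gauss}
In a stage with large parameter $k$, with probability at least $1-1/k$, every soft bit drawn is saturated and $a_\alpha=1$ for some $\alpha$.
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian, with density $\varphi$. For $u\ge0$ we have $\varphi(u+1)\le\P(g\ge u)\le\frac12e^{-u^2/2}$. In particular $\P(|g|\ge\tau)\ge k^{-1/200}$.

Put $T:=\sqrt{2\log J}\le24\sqrt{\log k}$, so that $\P(g>T)\le1/(2J)$. The $J$ events on which one of $g_0,\dots,g_{J-1}$ is at least $T+\tau$ and the others are at most $T$ are disjoint. Hence the gap $\gamma$ satisfies
\[
\P(\gamma\ge\tau)\ge\frac J2\,\varphi(T+\tau+1)=\frac1{\sqrt{8\pi}}\exp\Big(-T(\tau+1)-\frac{(\tau+1)^2}2\Big)\ge k^{-1/200},
\]
where we used $T\tau+\tau^2/2\le0.0025\log k$.

So a given soft bit fails to be saturated with probability at most $(1-k^{-1/200})^L\le\exp(-k^{1/200})$, and the same bound holds for the probability that no $a_\alpha$ equals one. There are at most $k^{270}$ such events, and a union bound completes the proof.
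\end{proof}

\end{document}
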